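\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\supp}{supp}
\newcommand{\osupp}{\supp^{\circ}}

\title[Submodules and spectral synthesis]{Submodules in groupoid C*-algebras without the normalizer hypothesis and a failure of spectral synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study when a closed $C_0(G^{(0)})$-bimodule $M$ in a reduced groupoid C*-algebra is the closure of $C_c(U)$ for an open set $U$.
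First, we show that this always happens if $G$ is principal and amenable at infinity and $MM^*M\subset M$.
As a corollary, a countable group is exact if and only if the Galois correspondence for intermediate C*-subalgebras holds for all of its free actions.
In the second part, we show that the condition $MM^*M\subset M$ cannot be removed, by proving that spectral synthesis fails for the discrete group $\SL_3(\F_2[t])^3$.
This also disproves the spectral theorem for bimodules over Cartan subalgebras of von Neumann algebras.
\end{abstract}

\maketitle

\section{Introduction}

An element of the reduced C*-algebra of an \'etale groupoid $G$ is a function on $G$, and one would like to describe subspaces of $C^*_r(G)$ by the supports of their elements.
Komura \cite{Komura} proved that, for effective $G$, a closed left $C_0(G^{(0)})$-submodule is of the form $\overline{C_c(U)}$ if and only if it is a closed linear span of normalizers.
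To apply this theorem, one has to approximate every element of the module by sums of normalizers in the module.
The known results which remove this hypothesis for a general bimodule or intermediate C*-subalgebra assume that $G$ is principal and that Fourier series on $G$ can be summed.
Amenable groupoids are treated in \cite{MS} and \cite[Theorem 4.5]{BEFPR}.
Free actions of groups with the Haagerup--Kraus approximation property (AP) are treated in \cite[Section 5]{BEFPR}, and the AP is also assumed in the noncommutative generalization \cite{KU}.
More recently, the authors of \cite{AAK} and \cite{LQH} covered groupoids with the Fej\'er property or with the Fourier coefficients approximation property; see also \cite{FK}.
In the other direction, counterexamples arise from groupoids which are not inner exact \cite{FK}.
These results leave open the case of exact groups without the AP, such as $\SL_3(\mathbb{Z})$ \cite{LS}.
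We show that intermediate C*-subalgebras and general bimodules behave differently in this range.

Our first main theorem (Theorem \ref{thm:main1}) needs no summation method.
Let $G$ be amenable at infinity, possibly with a twist, and let $M$ be a closed left $C_0(G^{(0)})$-submodule with $MM^*M\subset M$.
For effective $G$, we prove that $M$ is of the form $\overline{C_c(U)}$ as soon as the normalizers in $M$ cover the support of $M$.
If $G$ is principal and $M$ is a bimodule, no assumption on normalizers is needed at all.
Hence all intermediate C*-subalgebras come from open subgroupoids (Corollary \ref{cor:galois}).
This contains both the nuclear case and the AP case of the Galois correspondence in \cite{BEFPR}.
For groups, exactness is the optimal hypothesis (Corollary \ref{cor:exact}).

For general bimodules, one meets an old problem in harmonic analysis.
Does every $u$ in the Fourier algebra $A(\Gamma)$ of a discrete group lie in the closure of $uA(\Gamma)$?
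Equivalently, is every subset of $\Gamma$ a set of spectral synthesis?
The question goes back to Eymard \cite{Eymard}; see \cite{KL}.
The answer is affirmative for groups with the AP, and to our knowledge no counterexample was known.
Our second main theorem (Theorem \ref{thm:main2}) gives one.
For $\Gamma=\SL_3(\F_2[t])^3$, we construct $a\in C^*_r(\Gamma)$ and $f\in A(\Gamma)$ with disjoint supports and $\langle a,f\rangle=1$.
It follows that the normalizer hypothesis in Komura's theorem cannot be dropped for bimodules, even if $G$ is principal, minimal and amenable at infinity (Corollary \ref{cor:bimodule}).
It also follows that the spectral theorem for bimodules stated by Muhly, Saito and Solel \cite{MSS} is false (Corollary \ref{cor:vN}).
Its original proof has a gap, and its validity is recorded as an open question in \cite{CPZ,CS1}.

We use several ideas from earlier work.
The first theorem relies on operator norm localization \cite{CTWY,Sako}.
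The Heisenberg group estimate in the second is of the kind introduced by Lafforgue \cite{Lafforgue} and used in \cite{LS} to disprove the AP.
Moving through products of six root subgroups by means of such estimates is Oppenheim's method \cite{Oppenheim}.
Our use of second differences is modelled on Schwartz's example \cite{Schwartz}.
The new ingredients are the cut-off functions of Lemma \ref{lem:cutoff}, the factorization in Proposition \ref{prop:edge}, and the way in which these factorizations are glued.

Section 2 collects notation and known facts.
In Subsections \ref{sub:triple} and \ref{sub:galois}, we prove the first main theorem and the Galois correspondence.
Subsection \ref{sub:synthesis}, which is independent of these, contains the counterexample to spectral synthesis.
We apply it to bimodules in Subsection \ref{sub:bimodule}.

\section{Preliminaries}

\subsection{\'Etale groupoids and their C*-algebras}

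We refer to \cite{Renault,Sims} for the facts in this subsection.
\'Etale groupoids are locally compact and Hausdorff.
We write $d,r$ for the domain and range maps, and put $G_x=d^{-1}(x)$ and $G^x=r^{-1}(x)$.
The groupoid $G$ is principal if $(r,d)$ is injective, and effective if the interior of $\{\alpha\mid r(\alpha)=d(\alpha)\}$ is $G^{(0)}$.
If $K\subset G$ is compact, then $|K\cap G_x|$ and $|K\cap G^x|$ are bounded uniformly in $x$.

Let $\Sigma$ be a twist over $G$ and put $D=C_0(G^{(0)})$.
We regard elements of $C^*_r(G,\Sigma)$ as $C_0$-sections of the associated line bundle, so that $\|a\|_\infty\le\|a\|$.
For the trivial twist, these are functions and the algebra is $C^*_r(G)$.
Put $\osupp(a)=\{\alpha\mid a(\alpha)\neq0\}$.
For an open set $U$, let $C_c(U,\Sigma)$ be the space of continuous sections with compact support in $U$.
If $U$ is a bisection, the two norms agree on $C_c(U,\Sigma)$.
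We denote pointwise products by a dot.

We have $\|a\|=\sup_x\|\lambda_x(a)\|$, where $\lambda_x$ is the regular representation at $x\in G^{(0)}$.
After choosing a unit vector in each fibre, $\lambda_x(a)$ is a matrix indexed by $G_x$.
Its $(\alpha,\beta)$ entry depends linearly on $a(\alpha\beta^{-1})$ and has the same modulus.

An element $n$ is a normalizer if $nDn^*\cup n^*Dn\subset D$.
We call $n$ a \emph{monomial} if $\osupp(n)$ is a bisection.
Monomials are normalizers, and the converse holds for effective groupoids \cite[Proposition 4.8]{Renault}.
The support of a subspace $M\subset C^*_r(G,\Sigma)$ is the open set $\sigma(M)=\bigcup_{a\in M}\osupp(a)$.
By Urysohn's lemma, $\sigma(\overline{C_c(U,\Sigma)})=U$.

\begin{thm}[\cite{Komura}]\label{thm:komura}
Let $G$ be an effective \'etale groupoid.
A closed left $D$-submodule of $C^*_r(G)$ equals $\overline{C_c(U)}$ for some open set $U$ exactly when it is a closed linear span of normalizers.
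\end{thm}

\subsection{Property A}

We only need Yu's property A for the fibres $G_x$, uniformly in $x$.

\begin{defi}
An \'etale groupoid $G$ has \emph{property A} if, for every compact $K\subset G$ and $\varepsilon>0$, there is $N\in\N$ with the following property.
For each $x\in G^{(0)}$, there are functions $u_j\colon G_x\to[0,1]$, each nonzero at no more than $N$ points, such that $\sum_ju_j^2=1$ and
\[
\sum_ju_j(\alpha)u_j(\beta)\ge1-\varepsilon\qquad(\alpha,\beta\in G_x,\ \alpha\beta^{-1}\in K).
\]
\end{defi}

Recall that $G$ is amenable at infinity if it acts on a locally compact space $Y$, with a proper surjective anchor map $p\colon Y\to G^{(0)}$, in such a way that $G\ltimes Y$ is amenable \cite{AD}.
Amenable groupoids are examples.
So is $\Gamma\ltimes X$ for any action of an exact group $\Gamma$, since $\Gamma$ acts amenably on $\beta\Gamma$ \cite[Theorem 5.1.7]{BO} and we may take $Y=X\times\beta\Gamma$.
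Groups with the AP are exact \cite[Section 12.4]{BO}, and so are countable linear groups \cite{GHW}.
The following fact is standard.

\begin{prop}\label{prop:A}
An \'etale groupoid which is amenable at infinity has property A.
\end{prop}

\begin{proof}
The fibre $(G\ltimes Y)_y$ is a copy of $G_{p(y)}$, and the projection $G\ltimes Y\to G$ is proper.
So we may assume that $G$ is amenable.
Let $K$ be compact, $0<\varepsilon<1$ and $K_0=r(K)\cup d(K)$.
By \cite[Lemma 5.6.14]{BO}, there is $\zeta\in C_c(G)$ such that $\zeta^**\zeta\le1$ on $G^{(0)}$ and $|\zeta^**\zeta-1|\le\varepsilon$ on $K\cup K_0$.
For $\alpha\in G_x$ with $r(\alpha)\in K_0$, let $\xi_\alpha\in\ell^2(G_x)$ be the normalization of $\gamma\mapsto|\zeta(\gamma\alpha^{-1})|$.
For the other $\alpha$, put $\xi_\alpha=\delta_\alpha$.
If $\alpha\beta^{-1}\in K$, then $\langle\xi_\alpha,\xi_\beta\rangle\ge|\zeta^**\zeta(\alpha\beta^{-1})|\ge1-\varepsilon$.
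Hence the functions $u_\gamma(\alpha)=\xi_\alpha(\gamma)$, $\gamma\in G_x$, work with $N=1+\sup_y|G^y\cap\supp\zeta|$.
\end{proof}

\subsection{Fourier algebras}

Let $\Gamma$ be a discrete group and $\tau$ the canonical trace of $C^*_r(\Gamma)$.
For finitely supported functions $a,f\in\C\Gamma$, put $\langle a,f\rangle=\sum_ga(g)f(g)$ and $\|f\|_A=\tau\big((f^**f)^{1/2}\big)$.
We write $\|a\|$ for the norm in $C^*_r(\Gamma)$.
The Fourier algebra $A(\Gamma)$ is the completion of $\C\Gamma$ in $\|\cdot\|_A$.
It is a Banach algebra of functions on $\Gamma$ and the predual of the group von Neumann algebra \cite{Eymard}.
We have
\[
|\langle a,f\rangle|\le\|a\|\|f\|_A,\qquad
\|u*f*v\|_A\le\|u\|\|f\|_A\|v\|,\qquad
\|f\|_\infty\le\|f\|_A\le\|f\|_{\ell^2}.
\]
Both $\|\cdot\|$ and $\|\cdot\|_A$ are multiplicative on elementary tensors and do not change if $\Gamma$ is enlarged.
For a finite set $S\subset\Gamma$, put $m_S=|S|^{-1}1_S$.
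If $S$ is a subgroup, then $m_S$ is a projection.

We call $S\subset\Gamma$ a \emph{box} if $S=S_1\cdots S_k$ with $k\le6$, where each $S_i$ is a coset of a subgroup isomorphic to some $\F_2^n$ and the product map $S_1\times\dots\times S_k\to S$ is injective.

\begin{lem}\label{lem:sign}
For every box $S$, there is a function $\theta_S\colon S\to\{\pm1\}$ such that $\|\theta_S\|\le8|S|^{1/2}$ and $\|\theta_S\|_A\le|S|^{1/2}$.
\end{lem}

\begin{proof}
All Fourier coefficients of $(-1)^{w_1w_2}$ on $\F_2^2$ have modulus $2$.
Taking tensor products, with one constant factor if $n$ is odd, we get a $\pm1$-valued function on $\F_2^n$ of norm at most $\sqrt2\cdot2^{n/2}$.
Translate such a function to each $S_i$ and let $\theta_S$ be their convolution product.
The second inequality follows from $\|\cdot\|_A\le\|\cdot\|_{\ell^2}$.
\end{proof}

\section{Main theorems}

\subsection{Submodules closed under the triple product}\label{sub:triple}

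In this subsection, $\Sigma$ is a twist over an \'etale groupoid $G$.
For $a\in C^*_r(G,\Sigma)$ and $N\in\N$, put
\[
\|a\|_{(N)}=\sup\{\|P_F\lambda_x(a)P_F\|\mid x\in G^{(0)},\ F\subset G_x,\ |F|\le N\},
\]
where $P_F$ is the projection onto $\ell^2(F)$.
Note that $\|a\|_{(N)}\le\|a\|$ and $\|a\|_{(N)}\le N\|a\|_\infty$.

\begin{lem}[cf.\ \cite{CTWY,Sako}]\label{lem:onl}
Assume that $G$ has property A and let $K\subset G$ be compact.
Then there is $N$ such that $\|c\|\le2\|c\|_{(N)}$ for all $c\in C_c(G,\Sigma)$ supported in $K$.
\end{lem}

\begin{proof}
Let $n\ge1$ bound all $|K\cap G_x|$ and $|K\cap G^x|$.
Take $N$ and $(u_j)$ for $K$ and $\varepsilon=1/(2n)$.
Put $T=\lambda_x(c)$ and $T'=\sum_ju_jTu_j$.
Since $\xi\mapsto(u_j\xi)_j$ is an isometry, we have $\|T'\|\le\|c\|_{(N)}$.
Each row and each column of $T-T'$ has at most $n$ nonzero entries, and these have modulus at most $\varepsilon\|c\|$.
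Thus $\|T\|\le\|c\|_{(N)}+\|c\|/2$.
Taking the supremum over $x$ gives the claim.
\end{proof}

If $U$ is not closed, its characteristic function is not continuous.
The next lemma provides a substitute which is well behaved on all small submatrices at once.

\begin{lem}\label{lem:cutoff}
Let $U\subset G$ be open with $UU^{-1}U\subset U$, let $K_0\subset U$ be compact and let $N\in\N$.
Then there is $h\in C_c(U)$ such that $0\le h\le1$, $h|_{K_0}=1$ and $\|h\cdot a\|_{(N)}\le2\|a\|_{(N)}$ for all $a\in C^*_r(G,\Sigma)$.
\end{lem}

\begin{proof}
For $k\ge1$, choose inductively $h_k\in C_c(U)$ with $0\le h_k\le1$ and $h_k=1$ on $K_{k-1}$, and put
\[
K_k=(\supp h_k)(\supp h_k)^{-1}(\supp h_k).
\]
This is a compact subset of $U$ which contains $\supp h_k$.
Hence $h_k(\gamma)>0$ implies $h_{k+1}(\gamma)=1$.
In particular, for each $\gamma$ there are at most two $k$ with $h_k(\gamma)\neq h_{k+1}(\gamma)$.

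Fix $F\subset G_x$ with $|F|\le N$.
Call $k$ good if $h_k=h_{k+1}$ on $FF^{-1}$.
All but at most $2N^2$ values of $k$ are good.
If $k$ is good, then the matrix $(h_k(\alpha\beta^{-1}))_{\alpha,\beta\in F}$ is the characteristic function of a set $\mathcal R\subset F\times F$.
Assume that $(\alpha,\beta),(\alpha',\beta),(\alpha',\beta')\in\mathcal R$.
Then
\[
\alpha\beta'^{-1}=(\alpha\beta^{-1})(\alpha'\beta^{-1})^{-1}(\alpha'\beta'^{-1})\in K_k.
\]
So $h_k(\alpha\beta'^{-1})=h_{k+1}(\alpha\beta'^{-1})=1$, that is, $(\alpha,\beta')\in\mathcal R$.
Therefore $\mathcal R=\bigcup_iI_i\times J_i$, where the $I_i$ are pairwise disjoint and so are the $J_i$.
Entrywise multiplication by this matrix is the contraction $T\mapsto\sum_iP_{I_i}TP_{J_i}$.

For arbitrary $k$, entrywise multiplication has norm at most $N$, by comparison with the Hilbert--Schmidt norm.
Put $m=2N^3$ and $h=m^{-1}\sum_{k=1}^mh_k$.
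Then entrywise multiplication by $(h(\alpha\beta^{-1}))_{\alpha,\beta\in F}$ has norm at most $1+2N^3/m=2$.
Since $h$ does not depend on $F$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:synth}
Assume that $G$ has property A and that $U\subset G$ is open with $UU^{-1}U\subset U$.
If $a\in C^*_r(G,\Sigma)$ and $\osupp(a)\subset U$, then $a\in\overline{C_c(U,\Sigma)}$.
\end{prop}

\begin{proof}
Let $\varepsilon>0$ and take $b\in C_c(G,\Sigma)$ with $\|a-b\|\le\varepsilon$.
Take $N$ as in Lemma \ref{lem:onl} for $K=\supp b$.
The set $K_0=\{\gamma\mid|a(\gamma)|\ge\varepsilon/N\}$ is a compact subset of $U$.
Take $h$ as in Lemma \ref{lem:cutoff}.
Since $\|h\cdot a-a\|_\infty\le\varepsilon/N$, we have
\[
\|h\cdot b-b\|_{(N)}\le\|h\cdot(b-a)\|_{(N)}+\|h\cdot a-a\|_{(N)}+\|a-b\|_{(N)}\le4\varepsilon.
\]
The section $h\cdot b-b$ is supported in $K$, so $\|h\cdot b-b\|\le8\varepsilon$.
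Thus $h\cdot b\in C_c(U,\Sigma)$ and $\|h\cdot b-a\|\le9\varepsilon$.
\end{proof}

The following averaging lemma is known; see \cite[Proposition 3.10]{DP} and \cite{AAK,LQH}.
We give a short proof which needs no countability assumption.

\begin{lem}\label{lem:average}
Assume that $G$ is principal and $M\subset C^*_r(G,\Sigma)$ is a closed $D$-bimodule.
If $a\in M$ and $W\subset\osupp(a)$ is an open bisection, then $C_c(W,\Sigma)\subset M$.
\end{lem}

\begin{proof}
Let $n\in C_c(W,\Sigma)$.
Define $k\in C_c(r(W))$ by $k(r(\gamma))a(\gamma)=n(\gamma)$ for $\gamma\in W$.
Take $b\in C_c(G,\Sigma)$ with $\|a-b\|\le\varepsilon$ and put $L=\supp b\setminus W$.
Since $(r,d)$ is injective, the compact set $(r,d)(L)$ is disjoint from $(r,d)(W)$.
So we can cover $\supp n$ by finitely many open sets $W_i\subset W$ such that $r(W_i)\times d(W_i)$ is disjoint from $(r,d)(L)$.
Take $0\le h_i\in C_c(W_i)$ such that $\sum_ih_i^2\le1$, with equality on $\supp n$.
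Put $f_i=h_i\circ(r|_W)^{-1}\in D$ and $g_i=h_i\circ(d|_W)^{-1}\in D$.

The map $\Phi(c)=\sum_if_icg_i$ is a contraction and preserves $M$.
The section $k\Phi(b)$ belongs to $C_c(W,\Sigma)$, and its value at $\gamma\in W$ is $k(r(\gamma))b(\gamma)$.
Hence $\|k\Phi(b)-n\|\le\varepsilon\|k\|$, and so $\|k\Phi(a)-n\|\le2\varepsilon\|k\|$.
Since $k\Phi(a)\in M$ and $\varepsilon$ is arbitrary, we get $n\in M$.
\end{proof}

We can now prove the first main theorem.
Recall that for effective $G$, monomials are the same as normalizers.

\begin{thm}\label{thm:main1}
Let $\Sigma$ be a twist over an \'etale groupoid $G$ with property A; for example, let $G$ be amenable at infinity.
Let $M\subset C^*_r(G,\Sigma)$ be a closed left $D$-submodule with $MM^*M\subset M$.
Then the following are equivalent:
\begin{enumerate}
\item $M=\overline{C_c(U,\Sigma)}$ for some open set $U\subset G$;
\item $M$ is a closed linear span of monomials;
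\item for every $\gamma\in\sigma(M)$, there is a monomial $m\in M$ with $m(\gamma)\neq0$.
\end{enumerate}
If $G$ is principal and $M$ is a $D$-bimodule, then these conditions always hold.
\end{thm}

\begin{proof}
A partition of unity shows that (1) implies (2).
Continuity of the evaluation at $\gamma$ shows that (2) implies (3).

Assume (3) and put $U=\sigma(M)$.
As in \cite{Komura}, if $m\in M$ is a monomial, then each $n\in C_c(\osupp(m),\Sigma)$ has the form $km$ with $k\in D$.
By a partition of unity, $C_c(U,\Sigma)\subset M$.
Next, let $\alpha,\beta,\gamma\in U$ be such that $\alpha\beta^{-1}\gamma$ is defined.
Take monomials $n_1,n_2,n_3\in M$ which do not vanish at $\alpha,\beta,\gamma$, respectively.
Then $n_1n_2^*n_3\in M$ does not vanish at $\alpha\beta^{-1}\gamma$.
Hence $UU^{-1}U\subset U$, and Proposition \ref{prop:synth} gives $M\subset\overline{C_c(U,\Sigma)}$.
This proves (1).

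Under the last assumption, (3) follows from Lemma \ref{lem:average}.
\end{proof}

\subsection{Galois correspondence for exact groups and groupoids}\label{sub:galois}

For an open subgroupoid $H\subset G$, the closure of $C_c(H,\Sigma)$ is $C^*_r(H,\Sigma|_H)$ \cite{BEFPR}.

\begin{cor}\label{cor:galois}
Let $\Sigma$ be a twist over a principal \'etale groupoid $G$ with property A.
Then $H\mapsto C^*_r(H,\Sigma|_H)$ is a bijection from the set of open subgroupoids $G^{(0)}\subset H\subset G$ onto the set of all C*-subalgebras $D\subset B\subset C^*_r(G,\Sigma)$.
\end{cor}

\begin{proof}
The map is injective, since $H$ is the support of its image.
Given $B$, Theorem \ref{thm:main1} and its proof give $B=\overline{C_c(H,\Sigma)}$ for an open set $H$ with $HH^{-1}H\subset H$.
Since $G^{(0)}\subset H$, the set $H$ is a subgroupoid.
\end{proof}

\begin{cor}\label{cor:exact}
A countable group $\Gamma$ is exact if and only if the following holds for every free action of $\Gamma$ on a compact Hausdorff space $X$: each C*-subalgebra $C(X)\subset B\subset C(X)\rtimes_r\Gamma$ equals $C^*_r(H)$ for an open subgroupoid $H\subset\Gamma\ltimes X$.
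\end{cor}

\begin{proof}
If $\Gamma$ is exact, apply Proposition \ref{prop:A} and Corollary \ref{cor:galois}.

Assume that $\Gamma$ is not exact.
The action on $X=\beta\Gamma$ is free, and $C(X)\rtimes_r\Gamma$ is the uniform Roe algebra on $\ell^2(\Gamma)$.
Let $I$ be its ideal of ghosts, that is, of operators whose matrix entries tend to zero at infinity.
Since $\Gamma$ does not have property A \cite[Theorem 5.1.6]{BO}, the main theorem of \cite{RW} gives a non-compact $T\in I$.
Put $B=\ell^\infty(\Gamma)+I$.
Elements of $B$ vanish at every non-unit arrow with domain in $\beta\Gamma\setminus\Gamma$.
So if $B=C^*_r(H)$, then $B\subset\ell^\infty(\Gamma)+\mathbb K(\ell^2(\Gamma))$.
Thus $T$ is the sum of a compact operator and a diagonal ghost.
A diagonal ghost is compact, which is a contradiction.
\end{proof}

\subsection{Failure of spectral synthesis for a discrete group}\label{sub:synthesis}

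Put $R=\F_2[t]$ and $\Gamma_0=\SL_3(R)$.
This subsection is devoted to the second main theorem.

\begin{thm}\label{thm:main2}
Let $\Gamma=\Gamma_0\times\Gamma_0\times\Gamma_0$.
There are real-valued $a\in C^*_r(\Gamma)$ and $f\in A(\Gamma)$ such that $a(g)f(g)=0$ for all $g\in\Gamma$ and $\langle a,f\rangle=1$.
\end{thm}

We will find disjoint finite sets $T_n\subset\Gamma$ and write $m_{T_n}-m_{T_{n-1}}=a_n\cdot f_n$ with $\|a_n\|$ and $\|f_n\|_A$ summable.
If moreover $|f_n|=|f_{n+1}|$ on $T_n$, then the cross terms in $(\sum a_n)\cdot(\sum f_n)$ cancel.
The remaining terms telescope to zero at each point, although their total mass is $1$.
Below, $C$ denotes an absolute constant whose value may change from line to line.

Let $e_{ij}(p)\in\Gamma_0$ be the elementary matrix with $(i,j)$ entry $p$, and put
\[
(x_1,x_2,x_3,x_4,x_5,x_6)=(e_{12},e_{13},e_{23},e_{21},e_{31},e_{32}).
\]
We read the indices modulo $6$.
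Then $x_j(R)$ commutes with $x_{j\pm1}(R)$, and
\begin{equation}\label{eq:comm}
x_{j-1}(p)x_{j+1}(q)=x_{j+1}(q)x_{j-1}(p)x_j(pq).
\end{equation}
As the characteristic is $2$, this also holds with $j-1$ and $j+1$ exchanged.
Consider the two orders
\[
\mathrm{I}=(1,2,3,4,5,6),\qquad\mathrm{II}=(3,2,1,6,5,4).
\]
In either order, the product of the $x_j(p_j)$ determines $(p_1,\dots,p_6)\in R^6$.
Indeed, the first three factors parametrize the upper unitriangular group, the last three parametrize the lower one, and these two groups intersect trivially.

Let $L_c\subset R$ be the set of polynomials of degree exactly $c$.
For $\bd=(d_1,\dots,d_6)\in\N^6$, put
\[
S(\bd)=x_1(L_{d_1})x_2(L_{d_2})\cdots x_6(L_{d_6}).
\]
These sets are pairwise disjoint boxes, and $|S(\bd)|=2^{d_1+\dots+d_6}$.
Call $\bd$ \emph{reversible} if $d_2>d_1+d_3$ and $d_5>d_4+d_6$.
In this case, \eqref{eq:comm} shows that $S(\bd)$ is also the product of the sets $x_j(L_{d_j})$ in the order II.

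Let $\bd'$ be obtained from $\bd$ by adding $1$ to $d_j$.
We call the unordered pair $\{\bd,\bd'\}$ an \emph{edge} if $2\le j\le5$ or if both $\bd$ and $\bd'$ are reversible.
Its \emph{width} is
\[
\min\{d_{j-1},\ d_j,\ d_{j+1},\ d_{j-1}+d_{j+1}-d_j\}.
\]
For an edge, $S(\bd)$ and $S(\bd')$ are products in a common order in which $j$ stands between $j-1$ and $j+1$.
This is the order I if $2\le j\le5$, and the order II otherwise.

\begin{lem}\label{lem:path}
There are distinct $\bd_0,\bd_1,\ldots\in\N^6$ such that, for every $k\ge1$, the pair $\{\bd_{k-1},\bd_k\}$ is an edge of width at least $\sqrt{k/5}-2$.
\end{lem}

\begin{proof}
For $\ell\ge10$, start at $(\ell,3\ell,\ell,\ell,3\ell,\ell)$ and make the following moves in unit steps.
\begin{itemize}
\item Raise $d_3$ to $3\ell$, raise $d_2$ to $3\ell+3$, and lower $d_3$ to $\ell+1$.
\item Raise $d_4$ to $3\ell$, raise $d_5$ to $3\ell+3$, and lower $d_4$ to $\ell+1$.
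\item Raise $d_1$ to $\ell+1$, and raise $d_6$ to $\ell+1$.
\end{itemize}
We arrive at the starting point for $\ell+1$ after $8\ell+6$ steps.
The points in the last two steps are reversible, so every step is an edge.
In each step, $d_j\ge\ell$, one of $d_{j\pm1}$ is at least $\ell$, the other is at least $3\ell$, and the smaller value of $d_j$ is at most $3\ell+2$.
So the width is at least $\ell-2$.

Concatenate these paths for $\ell=10,11,\dots$.
If the $k$-th step belongs to the $\ell$-th path, then $k\le4\ell^2+10\ell\le5\ell^2$.
The sum $d_1+d_2+d_5+d_6$ never decreases, and both $d_3$ and $d_4$ are monotone as long as this sum is constant.
Hence no point is repeated.
\end{proof}

Next, we compute norms in finite Heisenberg subgroups.
Let $(x,z,y)$ be $(x_{j-1},x_j,x_{j+1})$ or $(x_{j+1},x_j,x_{j-1})$.
Let $X,Y,Z\subset R$ be finite subspaces with $XY\subset Z$.
Then $H=x(X)z(Z)y(Y)$ is a subgroup of order $|X||Y||Z|$.
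For a character $\chi\colon Z\to\{\pm1\}$, let $k(\chi)$ be the rank of the $\F_2$-bilinear form $(p,q)\mapsto\chi(pq)$ on $X\times Y$.
Define $[\chi]\in\C H$ by $[\chi](x(p)z(r)y(q))=\chi(r)$.

\begin{lem}\label{lem:heis}
We have $\|[\chi]\|_A=2^{k(\chi)/2}$.
If $\nu\colon Z\to\C$ and $b\in\C H$ is given by $b(x(p)z(r)y(q))=\nu(r)/(|X||Y|)$, then
\[
\|b\|=\max_\chi|\hat\nu(\chi)|\,2^{-k(\chi)/2},\qquad\text{where }\hat\nu(\chi)=\sum_{r\in Z}\nu(r)\chi(r).
\]
\end{lem}

\begin{proof}
In this proof, all products are convolutions.
The elements $P_\chi=|Z|^{-1}\sum_r\chi(r)z(r)$ are mutually orthogonal central projections in $\C H$.
Put $T_\chi=P_\chi m_{x(X)}m_{y(Y)}$.
Then $[\chi]=|H|T_\chi$ and $b=\sum_\chi\hat\nu(\chi)T_\chi$.

Let $Y_0=\{q\in Y\mid\chi(pq)=1\text{ for all }p\in X\}$, which has index $2^{k(\chi)}$ in $Y$.
By \eqref{eq:comm}, we have $P_\chi x(p)y(q)m_{x(X)}=\chi(pq)P_\chi y(q)m_{x(X)}$.
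Averaging over $p\in X$ and $q\in Y$, we obtain
\[
T_\chi T_\chi^*=2^{-k(\chi)}P_\chi m_{y(Y_0)}m_{x(X)}.
\]
The element $P_\chi m_{y(Y_0)}m_{x(X)}$ is a projection, because $P_\chi y(q)$ commutes with $x(X)$ for $q\in Y_0$.
Its trace is $(|Z||Y_0||X|)^{-1}=2^{k(\chi)}/|H|$.
Hence $\|T_\chi\|=2^{-k(\chi)/2}$ and $\|T_\chi\|_A=2^{k(\chi)/2}/|H|$.
Both assertions follow.
\end{proof}

In the proof of the theorem, $|f_n|$ has to follow $|T_n|^{-1/2}$ up to a polynomial factor.
The next lemma will let us double or halve $|f_n|$ at each step.
We write points of $\{0,1\}^4$ as words $w_0w_1w_2w_3$.

\begin{lem}\label{lem:cube}
For $\kappa\in\{1/2,2\}$, there are real functions $\phi,\psi$ on $\{0,1\}^4$ such that:
\begin{enumerate}
\item $\phi$ is affine, $\phi(1000)=1$ and $\phi(0100)=\phi(1100)=\kappa$;
\item $\psi$ is orthogonal to $1,w_0,w_1,w_2,w_3$;
\item $\psi\cdot\phi=\frac12(\delta_{0100}+\delta_{1100})-\delta_{1000}$.
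\end{enumerate}
\end{lem}

\begin{proof}
For $\kappa=1/2$, take $\phi=1-\frac12(w_1+w_2+w_3)$ and
\[
\psi=\delta_{0100}+\delta_{1100}-\delta_{1000}+\delta_{0011}-\delta_{0110}-\delta_{0101}.
\]
For $\kappa=2$, take $\phi=1+w_1-w_2-w_3$ and
\[
\psi=\tfrac14(\delta_{0100}+\delta_{1100})-\delta_{1000}+\tfrac14(\delta_{0001}+\delta_{1001})+\tfrac12(\delta_{1010}-\delta_{0111}).
\]
In each case, $\phi$ vanishes at the points of $\supp\psi$ other than $0100$, $1100$ and $1000$.
The three conditions are checked by substitution.
\end{proof}

\begin{prop}\label{prop:edge}
Let $s\ge1$ be an integer, $\kappa\in\{1/2,2\}$, and $\{\bd,\bd'\}$ an edge of width at least $16s$.
Put $S=S(\bd)$ and $S'=S(\bd')$.
Then there are real $a,f\in\C\Gamma_0$ such that $a\cdot f=m_{S'}-m_S$, $|f|=1$ on $S$, $|f|=\kappa$ on $S'$, and
\[
\|a\|\le C\,2^{11s}|S|^{-1/2},\qquad\|f\|_A\le C\,2^{-23s/2}|S|^{1/2}.
\]
\end{prop}

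\begin{proof}
If $(a,f)$ works for $(S',S,1/\kappa)$, then $(-a/\kappa,\kappa f)$ works for $(S,S',\kappa)$ with a larger $C$.
So we may assume that $d'_j=d_j+1$.
Put $c=d_j$.
Write $S$ and $S'$ in an order in which $z=x_j$ stands between its two neighbours, say $x$ on the left and $y$ on the right.
Let $b_1$ and $b_2$ be the degrees belonging to $x$ and $y$.
For a set $I$ of non-negative integers, let $V_I$ be the span of $\{t^i\mid i\in I\}$.

\emph{Step 1: a Heisenberg subgroup.}
For $0\le i<4s$, let $\bar\imath\in\{0,1,2,3\}$ be the residue of $i$ modulo $4$, and put
\[
\alpha_i=\max\{0,c-b_2+1\}+4i,\qquad\beta_i=c+\bar\imath-\alpha_i.
\]
The $\alpha_i$ are strictly increasing and the $\beta_i$ are strictly decreasing.
The assumption on the width gives $0\le\alpha_i<b_1$ and $0\le\beta_i<b_2$.
Since $\alpha_l+\beta_i=c+\bar\imath+4(l-i)$, we have
\begin{equation}\label{eq:sums}
\alpha_l+\beta_i\in
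\begin{cases}
[c-16s,c)&(l<i),\\
\{c+\bar\imath\}&(l=i),\\
[c+4,c+16s)&(l>i).
\end{cases}
\end{equation}
Put $X=V_{\{\alpha_i\}_i}$, $Y=V_{\{\beta_i\}_i}$, $Z=V_{[c-16s,c+16s)}$ and $Z_0=V_{[c-16s,c)}$.
Then $XY\subset Z$, so $H=x(X)z(Z)y(Y)$ is a subgroup.
Define
\[
H_0=x(X)\,z(t^c+Z_0)\,y(Y),\qquad H_1=x(X)\,z(t^{c+1}+\F_2t^c+Z_0)\,y(Y).
\]
We have $|H_0|=2^{24s}$ and $|H_1|=2^{24s+1}$.

\emph{Step 2: a factorization in $H$.}
Take $\phi,\psi$ as in Lemma \ref{lem:cube}.
For $r=\sum_ir_it^i\in Z$, let $w(r)$ be the word $r_cr_{c+1}r_{c+2}r_{c+3}$.
Put $\nu(r)=\psi(w(r))/|Z_0|$ if $\deg r<c+4$, and $\nu(r)=0$ otherwise.
Define $b,\Phi\in\C H$ by
\[
b(x(p)z(r)y(q))=\frac{\nu(r)}{|X||Y|},\qquad\Phi(x(p)z(r)y(q))=\phi(w(r)).
\]
By Lemma \ref{lem:cube}, $b\cdot\Phi=m_{H_1}-m_{H_0}$, $\Phi=1$ on $H_0$ and $\Phi=\kappa$ on $H_1$.

Since $\phi$ is affine, $\Phi$ is a linear combination, with absolutely bounded coefficients, of $[1]$ and the functions $[\chi_n]$, where $\chi_n(r)=(-1)^{r_{c+n}}$ and $0\le n\le3$.
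By \eqref{eq:sums}, the form attached to $\chi_n$ has a diagonal matrix with exactly $s$ nonzero entries.
Lemma \ref{lem:heis} gives $\|\Phi\|_A\le C2^{s/2}$.

Now assume that $\hat\nu(\chi)\neq0$.
Then $\chi$ is trivial on $Z_0$, because $\nu$ is $Z_0$-invariant.
Moreover, $\chi(t^{c+n})=-1$ for at least two $n\in\{0,1,2,3\}$.
Indeed, otherwise $\chi$ is an affine function of $w(r)$ on the support of $\nu$, and $\psi$ is orthogonal to affine functions.
By \eqref{eq:sums}, the form attached to $\chi$ has a triangular matrix with at least $2s$ nonzero diagonal entries.
So $k(\chi)\ge2s$.
Since $|\hat\nu(\chi)|\le\|\psi\|_{\ell^1}$, Lemma \ref{lem:heis} gives $\|b\|\le C2^{-s}$.

\emph{Step 3: the remaining factors.}
Put $X'=t^{b_1}+V_{[0,b_1)\setminus\{\alpha_i\}_i}$, $Y'=t^{b_2}+V_{[0,b_2)\setminus\{\beta_i\}_i}$ and $Z'=V_{[0,c-16s)}$.
Let $P$ be the product of the factors of $S$ to the left of $x$, followed by $x(X')z(Z')$.
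Let $Q$ be $y(Y')$, followed by the factors of $S$ to the right of $y$.
Then $P$ and $Q$ are boxes.
Since $z(R)$ commutes with $x(R)$, we have $S=PH_0Q$ and $S'=PH_1Q$.
The product map $P\times H\times Q\to\Gamma_0$ is injective, because a product determines its six coordinates and each coordinate splits uniquely.
In particular, $|P||Q|=2^{-24s}|S|$.
Using Lemma \ref{lem:sign}, put
\[
a=\frac1{|P||Q|}\,\theta_P*b*\theta_Q,\qquad f=\theta_P*\Phi*\theta_Q.
\]
For $(u,h,v)\in P\times H\times Q$, injectivity gives
\[
|f(uhv)|=|\Phi(h)|,\qquad a(uhv)f(uhv)=\frac{b(h)\Phi(h)}{|P||Q|}.
\]
So $a\cdot f=m_{S'}-m_S$, and $|f|$ has the required values.
Finally,
\begin{align*}
\|a\|&\le64(|P||Q|)^{-1/2}\|b\|\le C\,2^{12s-s}|S|^{-1/2},\\
\|f\|_A&\le64(|P||Q|)^{1/2}\|\Phi\|_A\le C\,2^{-12s+s/2}|S|^{1/2}.\qedhere
\end{align*}
\end{proof}

We have no useful control of the supports of $a$ and $f$ in Proposition \ref{prop:edge}.
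This is the reason for using three copies of $\Gamma_0$.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Put $S_k=S(\bd_k)$, with $\bd_k$ as in Lemma \ref{lem:path}.
For $k\ge0$, define subsets of $\Gamma$ by
\begin{align*}
T_{3k+1}&=S_{k+1}\times S_k\times S_k,&\Omega_{3k+1}&=\Gamma_0\times S_k\times S_k,\\
T_{3k+2}&=S_{k+1}\times S_{k+1}\times S_k,&\Omega_{3k+2}&=S_{k+1}\times\Gamma_0\times S_k,\\
T_{3k+3}&=S_{k+1}\times S_{k+1}\times S_{k+1},&\Omega_{3k+3}&=S_{k+1}\times S_{k+1}\times\Gamma_0.
\end{align*}
Since the $S_k$ are pairwise disjoint, so are the $T_n$, and
\begin{equation}\label{eq:overlap}
\Omega_n\cap\Omega_{n+1}=T_n,\qquad\Omega_n\cap\Omega_{n'}=\emptyset\quad(|n-n'|\ge2).
\end{equation}
We pass from $T_{n-1}$ to $T_n$ by moving one factor along the $\lceil n/3\rceil$-th edge.
In particular, $|T_n|/|T_{n-1}|\in\{1/2,2\}$.

Put $s_n=\lceil8\log_2n\rceil$ and $\eta_n=\log_2(n^{90}|T_n|^{-1/2})$.
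Fix $n_0$ so large that, for all $n>n_0$, the $\lceil n/3\rceil$-th edge has width at least $16s_n$ and $|\eta_n-\eta_{n-1}|\le1$.
Choose inductively $\rho_n>0$ for $n\ge n_0$ such that
\[
|\log_2\rho_n-\eta_n|\le1,\qquad\rho_n/\rho_{n-1}\in\{1/2,2\}\quad(n>n_0).
\]
This is possible because $|\log_2\rho_{n-1}-\eta_n|\le2$ at each stage.

For $n>n_0$, apply Proposition \ref{prop:edge} to the moving factor with $s=s_n$ and $\kappa=\rho_n/\rho_{n-1}$.
Call the resulting pair $(a',f')$.
Let $a_n$ be the tensor product of $\rho_{n-1}^{-1}a'$ in the moving factor and $|S_k|^{-1}\theta_{S_k}$ in each of the two other factors $S_k$ of $T_n$.
Define $f_n$ in the same way from $\rho_{n-1}f'$ and $\theta_{S_k}$.
Then $a_n$ and $f_n$ are real and supported in $\Omega_n$, and
\[
a_n\cdot f_n=m_{T_n}-m_{T_{n-1}},\qquad|f_n|=\rho_{n-1}\text{ on }T_{n-1},\qquad|f_n|=\rho_n\text{ on }T_n.
\]
Since $n^8\le2^{s_n}\le2n^8$, Proposition \ref{prop:edge} and Lemma \ref{lem:sign} give
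\[
\|a_n\|\le C\rho_n^{-1}n^{88}|T_n|^{-1/2}\le Cn^{-2},\qquad
\|f_n\|_A\le C\rho_nn^{-92}|T_n|^{1/2}\le Cn^{-2}.
\]
We also put $a_{n_0}=\rho_{n_0}^{-1}m_{T_{n_0}}$ and $f_{n_0}=\rho_{n_0}1_{T_{n_0}}$.
Now the series
\[
a=\sum_{n\ge n_0}a_n\in C^*_r(\Gamma),\qquad f=\sum_{n\ge n_0}f_n\in A(\Gamma)
\]
converge absolutely.

We claim that $a_n\cdot f_{n'}+a_{n'}\cdot f_n=0$ for $n<n'$.
By \eqref{eq:overlap}, it suffices to check this for $n'=n+1$ and at a point $g\in T_n$.
There, $f_{n+1}(g)=\epsilon f_n(g)\neq0$ for some $\epsilon\in\{\pm1\}$, while
\[
a_n(g)f_n(g)=|T_n|^{-1}=-a_{n+1}(g)f_{n+1}(g).
\]
Hence $a_{n+1}(g)=-\epsilon a_n(g)$, and the claim follows.

Each point lies in at most two of the sets $\Omega_n$.
So the claim gives, pointwise,
\[
a\cdot f=\sum_{n\ge n_0}a_n\cdot f_n=m_{T_{n_0}}+\sum_{n>n_0}(m_{T_n}-m_{T_{n-1}})=0.
\]
On the other hand, the double series $\langle a,f\rangle=\sum_{n,n'}\langle a_n,f_{n'}\rangle$ converges absolutely.
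Its off-diagonal terms cancel in pairs by the claim.
Since $\langle a_{n_0},f_{n_0}\rangle=1$ and $\langle a_n,f_n\rangle=0$ for $n>n_0$, we obtain $\langle a,f\rangle=1$.
\end{proof}

\subsection{A bimodule which is not spanned by normalizers}\label{sub:bimodule}

Let $\Gamma$, $a$ and $f=\sum f_n$ be as in Theorem \ref{thm:main2} and its proof, and put $E=\{g\in\Gamma\mid a(g)\neq0\}$.

\begin{cor}\label{cor:fourier}
The element $a$ is not in the weak* closed linear span of $\{\lambda_g\mid g\in E\}$.
The set $E$ is not a set of spectral synthesis for $A(\Gamma)$, and $f\notin\overline{f\cdot A(\Gamma)}$.
\end{cor}

\begin{proof}
The normal functional $f$ annihilates $\lambda_g$ for $g\in E$, but not $a$.
Likewise, $a$ annihilates all finitely supported functions which vanish on $E$, but not $f$.
The closure of these functions contains $f\cdot A(\Gamma)$, since $\C\Gamma$ is dense in $A(\Gamma)$.
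\end{proof}

Let $X$ be the closure of $\Gamma$ in the profinite group $\SL_3(\F_2[[t]])^3$.
It is a Cantor set.
The action of $\Gamma$ on $X$ by left translation is free and minimal, and it preserves the Haar measure $\mu$.
Since $\Gamma$ is linear, it is exact.
Hence $G=\Gamma\ltimes X$ is principal, minimal and amenable at infinity.
We regard $C^*_r(\Gamma)$ as a subalgebra of $C^*_r(G)=C(X)\rtimes_r\Gamma$, which in turn lies in the II$_1$ factor $\mathcal M=L^\infty(X,\mu)\rtimes\Gamma$.

Let $\tau_\mu$ be the trace of $\mathcal M$, which extends $\tau$.
The functional $b\mapsto\tau_\mu(f_n^*b)$ on $\mathcal M$ is normal and has norm $\|f_n\|_A$.
So $\omega(b)=\sum_n\tau_\mu(f_n^*b)$ defines a normal functional, and
\begin{equation}\label{eq:omega}
\omega(a)=1,\qquad\omega(h\lambda_g)=f(g)\int h\,d\mu=0\quad(g\in E,\ h\in L^\infty(X,\mu)).
\end{equation}

\begin{cor}\label{cor:bimodule}
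The closed $C(X)$-bimodule $M\subset C^*_r(G)$ generated by $a$ is not of the form $\overline{C_c(U)}$, and it is not a closed linear span of normalizers.
In particular, the condition $MM^*M\subset M$ cannot be removed from Theorem \ref{thm:main1}.
\end{cor}

\begin{proof}
We have $\sigma(M)=E\times X$.
So if $M=\overline{C_c(U)}$, then $U=E\times X$.
By \eqref{eq:omega}, $\omega$ vanishes on $C_c(E\times X)$ but not at $a\in M$.
This proves the first assertion, and the second follows from Theorem \ref{thm:komura}.
Finally, $M$ satisfies condition (3) of Theorem \ref{thm:main1} by Lemma \ref{lem:average}.
\end{proof}

The statement in \cite{MSS} reads as follows.
In the von Neumann algebra of a countable measured equivalence relation $\mathcal R$ on $(X,\mu)$, every weak* closed $L^\infty(X,\mu)$-bimodule is the set of all operators supported in some Borel subset of $\mathcal R$.

\begin{cor}\label{cor:vN}
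This statement is false for the orbit equivalence relation of $\Gamma\curvearrowright(X,\mu)$.
\end{cor}

\begin{proof}
The von Neumann algebra of this relation is $\mathcal M$.
Let $M_0$ be the weak* closed linear span of $\bigcup_{g\in E}L^\infty(X,\mu)\lambda_g$.
Assume that $M_0$ consists of all operators supported in $\mathcal Q\subset\mathcal R$.
Then $\mathcal Q$ contains the graph of each $g\in E$ up to a null set, so $a\in M_0$.
This contradicts \eqref{eq:omega}.
\end{proof}

\begin{rem}
The functional $\omega$ can be defined whenever $\Gamma$ acts on a unital C*-algebra $B$ with an invariant trace.
Then $a\in B\rtimes_r\Gamma$ has its Fourier coefficients supported in $E$, but it is not in the closed linear span of $\bigcup_{g\in E}B\lambda_g$.
The Bernoulli action on $\bigotimes_\Gamma M_2(\C)$ thus answers the question raised in \cite[Section 3]{CS2} for outer actions on simple C*-algebras.
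\end{rem}

\begin{rem}
The arXiv versions of \cite{FK} and \cite{AAK} state that an element lies in $\overline{C_c(U)}$ whenever its open support $U$ is closed.
That statement is extrapolated from a lemma about clopen subgroupoids.
Every subset of a discrete group is clopen, so Corollary \ref{cor:fourier} shows that the lemma does not extend to arbitrary clopen sets.
\end{rem}

\begin{rem}
Theorem \ref{thm:main2} passes to every discrete group containing $\Gamma$, such as $\SL_n(\F_2[t])$ with $n\ge9$.
Our proof uses large finite subgroups, and we do not know whether spectral synthesis fails for $\SL_3(\mathbb Z)$, or for every group without the AP.
\end{rem}

\end{document}
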